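\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{problem}[lemma]{Problem}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\P{\mathbb{P}}\def\E{\mathbb{E}}
\def\B{\mathbb{B}}\def\Sh{\mathbb{A}}\def\Sp{\mathbb{S}}
\def\BP{\mathbf{P}}\def\BE{\mathbf{E}}\def\bh{\mathbf{h}}
\def\TT{\mathcal{T}}\def\SS{\mathcal{S}}\def\CB{\mathcal{B}}
\def\sa{\mathsf{a}}\def\sA{\mathsf{A}}\def\sK{\mathsf{K}}
\def\fd{\mathfrak{d}}\def\err{\mathfrak{e}}\def\dw{d_{\mathrm{w}}}
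\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}

\title{Varadhan's formula for Liouville Brownian motion in dimension $d>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $d>2$ and $\gamma\in(0,\sqrt{2d})$. We determine the short-time behaviour, away from the diagonal, of the heat kernel $p_t$ of Liouville Brownian motion in $\R^d$. We show that $-t^{1/(\dw-1)}\log p_t(x,y)$ converges in probability to $\fd(x,y)^{\dw/(\dw-1)}$, where $\fd$ is an exponential metric of the log-correlated Gaussian field which is covariant under all similarities. The walk dimension is $\dw=\alpha d_\gamma/\gamma$, where $\alpha$ is the parameter of the clock and $d_\gamma$ is the Hausdorff dimension of the metric. In contrast with the planar case, it is strictly smaller than $d_\gamma$. We also prove almost sure two-sided sub-Gaussian bounds, for all pairs of points at once and with deterministic constants. These results solve a problem of Bertacco and Gwynne.
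\end{abstract}

\tableofcontents

\section{Introduction}
The distance function of a Riemannian manifold can be read off from its heat kernel: by Varadhan's formula \cite{Var}, $-2t\log p_t(x,y)\to\dist(x,y)^2$ as $t\to0$. In this paper we prove a formula of this kind for the higher-dimensional analogue of \emph{Liouville quantum gravity} (LQG).

Let $\bh$ be the whole-space \emph{log-correlated Gaussian field} (LGF) on $\R^d$, with covariance $-\log|x-y|$ and with average zero on the unit sphere. For $\gamma\in(0,\sqrt{2d})$, put
\[
Q=\frac d\gamma+\frac\gamma2,\qquad \alpha=Q-\sqrt{Q^2-4}.
\]
Besides the volume measure $e^{\gamma\bh}dx$, two objects have been attached to $\bh$. The first is a diffusion, \emph{Liouville Brownian motion} (LBM), which is Brownian motion run with the clock $\int e^{\alpha\bh(B_s)}ds$. It was introduced in the plane in \cite{GRV,Ber} and in higher dimensions in \cite{DHKS,BG}. The value of $\alpha$ is dictated by covariance under dilations \cite{BG}. The second is a distance, in which the length of a path is formally $\int e^{\xi\bh}|dx|$. For $d>2$, Ding, Gwynne and Zhuang \cite{DGZ} proved that its natural approximations are tight, and Contreras Hip and Zhuang \cite{CHZ} showed that the subsequential limits satisfy a list of axioms. These limits have Hausdorff dimension $d_\gamma=\gamma/\xi$.

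The two constructions are unrelated, and it is natural to ask whether they describe the same geometry. Bertacco and Gwynne \cite[Section~2.5]{BG} pose a concrete version of this question. They ask for the value of
\begin{equation}\label{eq:problem}
\lim_{t\to0}\frac{\log|\log p_t(x,y)|}{|\log t|},
\end{equation}
where $p_t$ is the heat kernel of the LBM in dimension $d>2$.

The earlier work on this question concerns $d=2$. There, continuity of $p_t$ and bounds in terms of the Euclidean distance were proved in \cite{MRVZ,AK}. Ding, Zeitouni and Zhang \cite{DZZ} showed that \eqref{eq:problem} equals $1/(d_\gamma-1)$. For $\gamma=\sqrt{8/3}$, Andres, Kajino, Kavvadias and Miller \cite{AKKM} used the Brownian map to bound $-\log p_t$ in terms of the LQG metric, up to a polylogarithmic factor.

We answer the question for all $d>2$ and $\gamma\in(0,\sqrt{2d})$. We find the exponent \eqref{eq:problem}, we estimate $-\log p_t$ up to a constant factor, and we prove that after rescaling it converges to a power of the distance (Theorems~\ref{th:A} and~\ref{th:B}).

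\section{Main results}
Throughout, $d>2$ and $\gamma\in(0,\sqrt{2d})$, so that $Q>\sqrt{2d}$. We let $\xi$ be the parameter at which the distance exponent of \cite{DGZ} equals $Q$. The \emph{walk dimension} is
\[
\dw=\frac\alpha\xi=\frac{\alpha\,d_\gamma}{\gamma}.
\]
We write $p_t(x,y)$ for the transition density of the LBM of $\bh$ with respect to the chaos measure with parameter $\alpha$. Lemma~\ref{lm:kernel} provides a jointly continuous version. The open ball of radius $R$ around the origin is $\B_R$.

\subsection{Exponential metrics}
By a \emph{field} we mean an LGF plus a possibly random continuous function. For a length metric $D$ and an open set $U$, the internal metric $D(\cdot,\cdot;U)$ is defined by minimising length over paths in $U$.

\begin{definition}[\cite{CHZ}]
A \emph{weak exponential metric} is a measurable map $g\mapsto D_g$, with values in the metrics on $\R^d$ that induce the Euclidean topology, such that the following hold for every field $g$.
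\begin{enumerate}[(I),itemsep=0pt]
\item Almost surely $D_g$ is a length metric.
\item For each open set $U$, the metric $D_g(\cdot,\cdot;U)$ is determined by $g|_U$.
\item Almost surely, for all continuous $f$, the metric $D_{g+f}$ is obtained by weighting $D_g$-length by $e^{\xi f}$.
\item For each $z$, almost surely $D_{g(\cdot+z)}=D_g(\cdot+z,\cdot+z)$.
\item With $\bh_r(0)$ the spherical average, the metrics $r^{-\xi Q}e^{-\xi\bh_r(0)}D_\bh(r\cdot,r\cdot)$, $r>0$, are locally uniformly tight, and every subsequential limit is a metric inducing the Euclidean topology.
\end{enumerate}
\end{definition}

We use the following results of \cite[Sections~1.2 and~1.3]{CHZ}. Weak exponential metrics exist, and the scaling constants in (V) can be taken to be $r^{\xi Q}$, as we have done. The identity map between $D_\bh$ and the Euclidean metric is almost surely locally H\"older in both directions, with exponents depending only on $d$ and $\gamma$. A deterministic set of Euclidean dimension $\beta$ has $D_\bh$-dimension $\xi^{-1}(Q-\sqrt{Q^2-2\beta})$.

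A segment has dimension at least one in any metric, so $\xi\le Q-\sqrt{Q^2-2}<\alpha/2$. Since also $\alpha<\gamma$, we have
\[
2<\dw<d_\gamma.
\]

\subsection{Short-time asymptotics of the heat kernel}
\begin{theoremA}[Varadhan's formula]\label{th:A}
There is a weak exponential metric $\fd$ such that, for every $R>0$,
\[
\sup_{x,y\in\B_R}\Bigl|\,t^{\frac1{\dw-1}}\log p_t(x,y)+\fd_\bh(x,y)^{\frac{\dw}{\dw-1}}\Bigr|\longrightarrow0
\]
in probability as $t\to0$. It has the following further properties.
\begin{enumerate}[(i),itemsep=0pt]
\item For each similarity $\Psi$ and each field $g$, almost surely $\fd_g(\Psi\cdot,\Psi\cdot)=\fd_{g\circ\Psi+Q\log|\Psi'|}$.
\item Every weak exponential metric is bi-Lipschitz equivalent to $\fd$, with a deterministic constant. If it satisfies (i) for $\Psi(x)=2x$, then it is a deterministic multiple of $\fd$.
\end{enumerate}
\end{theoremA}

The second result holds almost surely, and remains informative when $x$ and $y$ approach each other.

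\begin{theoremA}[Two-sided sub-Gaussian bounds]\label{th:B}
Let $D$ be a weak exponential metric and put
\[
\Phi_t(x,y)=\bigl(D_\bh(x,y)^{\dw}/t\bigr)^{1/(\dw-1)}.
\]
There is a deterministic $C$ such that almost surely, for every $R$, all small enough $t$ and all $x,y\in\B_R$,
\[
C^{-1}\Phi_t(x,y)-|\log t|^{d+2}\le-\log p_t(x,y)\le C\,\Phi_t(x,y)+|\log t|^{d+2}.
\]
\end{theoremA}

\begin{corollary}
Almost surely, for all $x\neq y$, the limit \eqref{eq:problem} exists and equals $\dfrac{\gamma}{\alpha d_\gamma-\gamma}$.
\end{corollary}

In particular, the planar value $1/(d_\gamma-1)$ is not the answer in any dimension $d>2$.

\subsection{Outline and main differences with the two-dimensional case}
We study the Laplace transform of the time the LBM takes to travel from $x$ to a small ball around $y$. Minus its logarithm is an approximate metric, which we call the \emph{Agmon distance} (Section~\ref{sec:prelim}). Related objects appear in the work of Shen \cite{Shen} on Schr\"odinger operators with measure potentials, from which we borrow a local length scale, and in that of Sznitman \cite{Szn} on Brownian motion among obstacles.

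Take the Laplace parameter to be $e^{\alpha s}$. A ball of radius $r$ in which $\bh_r+Q\log r\approx-s$ costs order one to cross in the Agmon distance, and has metric size $e^{-\xi s}$. This explains the ratio $\alpha/\xi$. In Section~\ref{sec:cover} we show that \emph{every} path can be covered by $n$ such balls while crossing order $n$ disjoint shells of the same kind. Coverings by good annuli are standard in the plane \cite{GM,DG2}. Here we must lose no logarithms, and there is a new obstacle. A gradient of size $b$ in the coarse field has probability about $e^{-cb^2}$ but affects $b^d$ smaller balls, so for $d>2$ a plain Peierls argument fails. We overcome this by using the inequality $Q>\sqrt{2d}$. Theorem~\ref{th:B} follows in Section~\ref{sec:const}.

In Section~\ref{sec:conv} we prove that the Agmon distance converges. Let $C_*$ be the best constant in the upper bound by the metric. If a smaller ratio occurred with positive probability, we show that geodesics would use such shortcuts with positive frequency, which would improve $C_*$. Comparing optimal constants and steering geodesics with bump functions is the strategy of Gwynne and Miller \cite{GM}. Counting local modifications is due to Ding and Gwynne \cite{DG1}, and goes back to \cite{BK}. The Agmon distance does not satisfy (III), so we only ever steer geodesics of the metric, and we must pass from one sequence of Laplace parameters to all of them. Section~\ref{sec:var} deduces Theorem~\ref{th:A}.

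\subsection{Some open problems}
We only compare the subsequential limits of \cite{DGZ} with $\fd$ up to constants. Two further questions are left open.

\begin{problem}
Prove that the convergence in Theorem~\ref{th:A} holds almost surely.
\end{problem}

\begin{problem}
The LBM also exists for $Q\in(2,\sqrt{2d}]$ \cite{BG}. Extend Theorem~\ref{th:A} to this range, for typical $x$ and $y$.
\end{problem}

\section{Background and preliminaries}\label{sec:prelim}
\subsection*{Basic and recurrent notation}
The constants $c,C$ are deterministic and do not depend on $R$. The constants $c_R,C_R$ may be random and may depend on $R$. Under $\BP_x$, the process $B$ is a Brownian motion from $x$. Its hitting time of a closed set $K$ is $\sigma_K$, and its exit time from an open set $V$ is $\tau_V$. We write $\|\cdot\|$ for the norm of $C^d(\B_8)$.

By (V), $D_\bh(\partial\B_r,\partial\B_{2r})\to\infty$ in probability as $r\to\infty$. Hence $D_\bh$-bounded sets are bounded, and geodesics exist.

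\subsection{The white noise decomposition}
Fix a smooth radial function $\mathfrak K\ge0$, supported in $\B_{1/20}$, with $\int\mathfrak K^2=1$. Let $W$ be a white noise on $\R^d\times(0,\infty)$. For $k\ge1$ set
\[
\psi_k(w)=\int_{2^{-k}}^{2^{1-k}}\!\int_{\R^d}\mathfrak K\Bigl(\frac{w-y}t\Bigr)t^{-\frac{d+1}2}\,W(dy,dt).
\]
Define $\psi_0$ in the same way, with $t\in(1,\infty)$ and with $\mathfrak K(y/t)$ subtracted from the kernel. Put
\[
\phi=\sum_{k\ge1}\psi_k,\qquad h=\psi_0+\phi,\qquad X_k=\sum_{i=0}^k\psi_i-Qk\log2.
\]
Then $h$ is an LGF \cite[Section~1.1]{DGZ}, so we may take $\bh$ to be $h$ plus a random constant. We work with $h+s$, where $s$ is a large real number.

A \emph{node} is a pair $v=(k,z_v)$ with $k\ge0$ and $z_v\in d^{-1}2^{-k}\Z^d$. Its level is $k$ and its radius is $r_v=2^{-k}$. Every point is within $r_v/2$ of a node $v$ of any given level. The \emph{coordinates of $v$} are given by $w\mapsto z_v+r_vw$. In these coordinates the field $h+s$ becomes
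\begin{equation}\label{eq:coord}
(h+s)(z_v+r_v\cdot)+Q\log r_v=\phi_v+\chi_v,\qquad \chi_v=X_k(z_v+r_v\cdot)+s,
\end{equation}
where $\phi_v$ has the law of $\phi$ and is independent of $\chi_v$.

The spectral density of $\phi$ is comparable to $(1+|\zeta|)^{-d}$, so its Cameron--Martin space is $H^{d/2}(\R^d)$. Consequently $h$ and $\phi$ have equivalent laws on bounded sets, and for $\|\chi\|\le M$,
\begin{equation}\label{eq:ac}
\P\bigl[(\phi+\chi)|_{\B_7}\in E\bigr]\le C(M)\,\P\bigl[\phi|_{\B_7}\in E\bigr]^{1/2}.
\end{equation}

We also need shifts that are local in the noise. Let $f_0$ be continuous with compact support. Adding $\omega(y,t)=(t_0\int\mathfrak K)^{-1}f_0(y)t^{(1-d)/2}\mathbf 1_{t_0<t<2t_0}$ to $W$ adds to the field a mollification $f$ of $f_0$, by a non-negative kernel of radius $t_0/10$. We call such an $f$ a \emph{local shift}, and write $\omega_f=\omega$.

\subsection{The LBM and its heat kernel}
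Let $\mu_g$ be the chaos measure of a field $g$ with parameter $\alpha$, and let $F_g$ be the corresponding clock. The following facts hold almost surely \cite[Section~5 and Appendix~A]{BG}.

From every starting point, $F_h$ is a continuous, strictly increasing additive functional that tends to infinity, and its Revuz measure is $\mu_h$. The LBM $Z_t=B_{F_h^{-1}(t)}$ is a $\mu_h$-symmetric diffusion, and all its transition probabilities are absolutely continuous with respect to $\mu_h$. The measure $\mu_h$ has full support, and for a deterministic $\kappa_0>0$,
\begin{equation}\label{eq:kato}
\mu_h(B(x,r))\le C_R\,r^{d-2+\kappa_0}\qquad(x\in\B_R,\ r\le1).
\end{equation}
Adding a continuous function $f$ to the field multiplies $dF$ and $d\mu$ by $e^{\alpha f}$. A similarity $\Psi$ carries the LBM of $g\circ\Psi+Q\log|\Psi'|$ to that of $g$.

\begin{lemma}\label{lm:kernel}
Almost surely the LBM has a symmetric, jointly continuous transition density $p_t$. There are deterministic $m,\kappa_1>0$ such that, for $t\le1$ and $x,x',y\in\B_R$,
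\[
p_t(x,y)\le C_Rt^{-2m},\qquad |p_t(x,y)-p_t(x',y)|\le C_Rt^{-2m}|x-x'|^{\kappa_1},\qquad p_t(y,y)\ge c_R.
\]
\end{lemma}
\begin{proof}
Write $\mu=\mu_h$. Let $P_t=e^{-t\mathcal L}$ be the semigroup and $\mathsf R$ its $1$-resolvent. For $f\ge0$ we have $\|\mathsf Rf\|_1\le\|f\|_1$ and
\[
\mathsf Rf(x)\le C\int_{|x-y|\le1}|x-y|^{2-d}f(y)\,\mu(dy)+C\|f\|_1.
\]
By \eqref{eq:kato}, a fixed power larger than one of this kernel is integrable, locally uniformly in $x$. By Young's inequality, each application of $\mathsf R$ therefore lowers the reciprocal of the local integrability exponent by a fixed amount. So for some deterministic $m$ we have $\mathsf R^m(x,dy)=\varrho_x(y)\mu(dy)$, with $\|\varrho_x\|_1\le1$ and $\|\varrho_x\|_\infty\le C_R$ for $x\in\B_R$.

If $|f|\le1$, then on a ball $\mathsf Rf$ is a bounded harmonic function plus the Green potential of $(f-\mathsf Rf)\mu$. By \eqref{eq:kato} it is locally H\"older, uniformly in $f$. Thus $x\mapsto\varrho_x$ is locally H\"older in $L^1(\mu)$, and hence in $L^2(\mu)$. Set
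\[
p_t(x,y)=\bigl\langle\varrho_x,(1+\mathcal L)^{2m}e^{-t\mathcal L}\varrho_y\bigr\rangle.
\]
The spectral theorem gives continuity, the semigroup identity and the first two bounds.

For $f\in C_c$, the function $u=\int p_t(\cdot,y)f(y)\mu(dy)$ is a bounded continuous version of $P_tf$. By absolute continuity, $P_{t+t'}f(x)=\BE_x[u(Z_{t'})]$ for every $x$. Letting $t'\to0$ shows that $P_tf=u$ everywhere. Finally, $p_t(y,y)\ge p_1(y,y)=\|p_{1/2}(y,\cdot)\|_2^2$, which is positive and continuous in $y$.
\end{proof}

Let $T_K=F_h(\sigma_K)$ be the hitting time of $K$ by the LBM.

\begin{lemma}\label{lm:hit}
There is a deterministic $a_1$ such that, for $x,y\in\B_R$ and small $t$,
\begin{equation}\label{eq:hitlow}
p_t(x,y)\ge c_R\,\BP_x\bigl[T_{\bar B(y,t^{a_1})}\le t-t^2\bigr].
\end{equation}
If $U\ni x$ and $V\ni y$ are disjoint open sets with boundaries in $\B_R$, and $t=t_1+t_2$, then
\begin{equation}\label{eq:hitup}
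p_t(x,y)\le C_R(t_1\wedge t_2)^{-2m}\bigl(\BP_x[T_{U^c}\le t_1]+\BP_y[T_{V^c}\le t_2]\bigr).
\end{equation}
\end{lemma}
\begin{proof}
For a stopping time $T$ and $t'<t$, the strong Markov property gives
\[
\BE_x[p_{t-t'}(Z_{t'},y);T\le t']=\BE_x[p_{t-T}(Z_T,y);T\le t'].
\]
By Lemma~\ref{lm:kernel}, if $a_1$ is large then $p_u(w,y)\ge c_R$ for $u\in[t^2,t]$ and $|w-y|\le t^{a_1}$. This yields \eqref{eq:hitlow}. For \eqref{eq:hitup}, bound $\int p_{t_1}(x,w)p_{t_2}(w,y)\mu(dw)$ by the sum of the integrals over $U^c$ and $V^c$, and apply the identity to each.
\end{proof}

Both lemmas remain true if a random constant is added to $h$.

\subsection{The Agmon distance}
For a field $g$, put $\Pi_g(U)=\sup_w\int_U|w-w'|^{2-d}\mu_g(dw')$ and
\[
\rho_g(x)=\sup\{r:\Pi_g(B(x,4r))\le1\},\qquad \CB_g(x)=\bar B(x,\rho_g(x)).
\]
The function $\rho_g$ is positive and $\frac14$-Lipschitz, and $\rho_{g+s}\to0$ locally uniformly as $s\to\infty$. For $K$ closed and $V$ open, define
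\begin{gather*}
\sa_g(x,K;V)=-\log\BE_x\bigl[e^{-F_g(\sigma_K)};\sigma_K<\tau_V\bigr],\qquad
\sA_g(x,y;V)=\sup_{x'\in\CB_g(x)}\sa_g(x',\CB_g(y);V),\\
\sK_g(x,y;V)=\inf_{P\subset V}\int_P\frac{|dw|}{\rho_g(w)\wedge\frac14\dist(w,\partial V)},
\end{gather*}
where $P$ runs from $x$ to $y$. We omit $V$ when $V=\R^d$, and we call $\sA_g$ the Agmon distance.

All three quantities are covariant under the change of coordinates \eqref{eq:coord}, and they decrease when $V$ is enlarged. Both $\sa_g$ and $\sK_g$ are determined by $g|_V$ and are non-decreasing in $g$. The strong Markov property gives
\begin{equation}\label{eq:triangle}
\sa_g(x,K';V)\le\sa_g(x,K;V)+\sup_{w\in K}\sa_g(w,K';V).
\end{equation}
In particular, $\sA_g(\cdot,\cdot;V)$ satisfies the triangle inequality.

\begin{lemma}\label{lm:agmon}
The following hold, with $C=C(d)$.
\begin{enumerate}[label={(A\arabic*)},itemsep=0pt]
\item\label{A1} $\sA_g(x,y)\le C(1+\sK_g(x,y))$.
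\item\label{A2} $\sa_g(x,\bar B(y,r))\le\sA_g(x,y)+C\bigl(1+\log_+(\rho_g(y)/r)\bigr)$.
\item\label{A3} If $\dist(x,K)\ge4\rho_g(x)$, then $\sa_g(x',K)\le\sa_g(x,K)+C$ for all $x'\in\CB_g(x)$. Consequently $\sA_g(x,y)\le\sa_g(x,K)+\sup_{w\in K}\sA_g(w,y)+C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U=B(x,4\rho_g(x))$. The mean of $F_g(\tau_U)$ is at most $C$ from every starting point. If $|x'-x|\le\rho_g(x)$, then from anywhere in $\CB_g(x)$ Brownian motion hits $\CB_g(x')$ before $\tau_U$ with probability at least $c$. By Markov's inequality, $\sA_g(x,x')\le C$. Chaining gives \ref{A1}. The same argument along concentric balls of halving radii gives \ref{A2}.

By the 3G inequality for balls \cite[Chapters~5 and~6]{CZ}, $\BE_{x'}[F_g(\tau_U)\mid B_{\tau_U}]\le C\,\Pi_g(U)\le C$. Put $u=e^{-\sa_g(\cdot,K)}$. Jensen's inequality and the classical Harnack inequality give
\[
u(x')\ge c\,\BE_{x'}[u(B_{\tau_U})]\ge c\,\BE_x[u(B_{\tau_U})]\ge c\,u(x).
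\]
The last assertion follows from \eqref{eq:triangle}.
\end{proof}

\section{A covering theorem for arbitrary paths}\label{sec:cover}
For $i=1,2,3$, let $\Sh_i=\{2i<|w|<2i+1\}$, and let $\Sp_i=\{|w|=2i+\frac12\}$ be its middle sphere. The \emph{shells} of a node $v$ are these sets in the coordinates of $v$. Put $B_v^*=B(z_v,8r_v)$.

A system of \emph{shell events} assigns to each $v$ and $i$ an event determined by $\phi_v|_{\Sh_i}$. A node is \emph{good} if at least two of its three events occur, and \emph{bad} otherwise.

A system of \emph{ball events with failure probability $p$} assigns to each $v$ an event $E_v$ which is determined by $\chi_v|_{\B_8}$ and by the restriction of $W$ to $B(z_v,9r_v)\times(0,r_v)$. We require that $E_v$ have probability at least $1-p$ for each fixed value of $\chi_v$. Ball events may depend on $s$.

A node $u$ is a \emph{parent} of $v$ if $r_u=2r_v$ and $|z_u-z_v|\le2r_u$. In that case $B_v^*\subset B_u^*$. Each node has at most $\Delta=\Delta(d)$ children. A \emph{tree} is a finite set of nodes in which each node $v$ of positive level has a chosen parent $\pi v$. Note that $|z_v-z_u|\le4r_u$ whenever $u=\pi^iv$.

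Set $k_s=\lceil a_0s\rceil$. We fix the constant $a_0$ so large that almost surely, for each $R$ and all large $s$, the following hold for nodes centred in $\B_{R+1}$.
\begin{itemize}[itemsep=0pt]
\item If the level of $v$ is between $k_s/2$ and $k_s$, then $\chi_v<0$ on $\B_8$.
\item If the level of $v$ is $k_s$, then $\Pi_{h+s}(B_v^*)\le e^{-s}$, and $B_v^*$ has diameter at most $1$ for $D_{h+s}$, for each weak exponential metric $D$ under consideration.
\end{itemize}
This is possible by the usual bound $\max_{\B_R}X_k\le(\sqrt{2d}-Q+o(1))k\log2$, by \eqref{eq:kato}, and by H\"older continuity.

Let $P$ be a continuous path in $\B_R$ with endpoints $x,y$. A node $v$ is \emph{met} if $P$ intersects $B(z_v,r_v)$. It is \emph{terminal} if its level is $k_s$. It is \emph{stopped} if it is terminal, or if
\[
v\text{ is good},\qquad\chi_v\le0\text{ on }\B_8,\qquad x,y\notin B_v^*.
\]
The tree $\TT(P)$ consists of the met nodes of level $0$ and, recursively, of the met nodes which have an unstopped parent in $\TT(P)$. We let $\pi v$ be such a parent.

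\begin{proposition}\label{pr:cover}
There are $p_0,c_0,M_0>0$, and for each $\delta>0$ there are $M(\delta),p(\delta)>0$, all depending otherwise only on $d$ and $\gamma$, with the following property. Suppose that every shell event has probability at least $1-p_0$. Then almost surely, for each $R$ and $\delta$ and all large $s$, every path $P$ in $\B_R$ satisfies the following, where $n=|\TT(P)|$.
\begin{enumerate}[label={(C\arabic*)},itemsep=0pt]
\item\label{C1} The balls $B(z_v,r_v)$, for the stopped nodes $v\in\TT(P)$, cover $P$.
\item\label{C2} At least $c_0n-s^{d+1}$ nodes of $\TT(P)$ are \emph{typical}, which means that they are good and not terminal, $x,y\notin B_v^*$, and $\|\chi_v\|\le M_0$.
\item\label{C3} At most $\delta n+s^{d+1}$ nodes of $\TT(P)$ have $\|\chi_v-\chi_v(0)\|>M(\delta)$.
\end{enumerate}
Moreover, the following holds with probability tending to one as $s\to\infty$, uniformly over systems of ball events with failure probability $p(\delta)$.
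\begin{enumerate}[resume,label={(C\arabic*)}]
\item\label{C4} For every path $P$ in $\B_R$, the event $E_v$ fails for at most $\delta n+s^{d+1}$ nodes of $\TT(P)$.
\end{enumerate}
\end{proposition}

\subsection{Bounds that hold for all trees}
The \emph{thickening} of a shell of $v$ is its $r_v/10$-neighbourhood. Shell events with disjoint thickenings are independent.

\begin{lemma}\label{lm:disjoint}
Let $\mathcal F$ be a finite set of nodes, each with two distinguished shells. One can select at least $c|\mathcal F|$ of these nodes, and one distinguished shell for each, so that the thickenings are disjoint. Here $c=c(d)$.
\end{lemma}
\begin{proof}
Go through $\mathcal F$ in order of increasing radius, and select a node whenever one of its two thickened shells avoids all those selected so far. Let $u$ be a rejected node, of level $k$. If it is blocked by a node of radius larger than $r_u/128$, charge $u$ to that node.

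Otherwise each of its two shells is blocked by a much smaller node. So there are two selected centres in $B_u^*$ at distance at least $r_u/2$. Fix an increasing sequence $(\mathcal N_i)_{i\in\Z}$, in which $\mathcal N_i$ is a maximal $2^{-i}/10$-separated set of selected centres. Then $\mathcal N_k$ has two distinct points within $8.1r_u$ of $z_u$, and they cannot both belong to $\mathcal N_{k-8}$. Charge $u$ to one that does not. Each centre enters the sequence at a single index, so each selected node is charged at most $C$ times.
\end{proof}

We use an elementary count. Suppose that a layered graph has $\varrho$ roots and that each vertex has at most $\Delta'$ children. Then the number of sets of $n$ non-root vertices, each with a parent in the set or among the roots, is at most
\begin{equation}\label{eq:count}
\binom{(n+\varrho)\Delta'}{n}\le e^\varrho(e\Delta')^n.
\end{equation}
From now on all nodes are centred in $\B_{R+1}$. Taking the lattice points of level $-1$ as roots, we see that at most $e^{\varrho(R)}(e\Delta)^n$ sets of $n$ nodes form a tree.

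For $v$ of level $k$, set $Y_v=\sum_{i=0}^dr_v^i\sup_{B_v^*}|\nabla^i\psi_k|$.

\begin{lemma}\label{lm:peierls}
There are $c_1,\eps,N_0,C>0$, depending only on $d$ and $\gamma$, with the following property. Let $\delta_0>0$, and let $p_0$ be small in terms of $\delta_0$. Then almost surely there is a finite $\Xi=\Xi(R)$ such that, for every tree $\SS$ with at most $m$ leaves:
\begin{enumerate}[(i),itemsep=0pt]
\item $\SS$ has at most $\delta_0|\SS|+\Xi$ bad nodes;
\item $\sum_{v\in\SS}Y_v^2\le C|\SS|+\Xi$;
\item for each $N\ge N_0$, there are at least $c_1|\SS|-N(m+\Xi)$ nodes $v=(k,z)\in\SS$, with distinct ancestors $\pi^Nv$, which are \emph{steep} in the sense that $X_k(z)<X_{k-N}(z)-\eps N$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By Lemma~\ref{lm:disjoint}, a given set $\mathcal F$ consists of bad nodes with probability at most $3^{|\mathcal F|}p_0^{c|\mathcal F|}$. Sum over trees $\SS$ and subsets with $|\mathcal F|\ge\delta_0|\SS|$, and use the Borel--Cantelli lemma.

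(ii) The $Y_v$ of positive level are identically distributed with Gaussian tails. They split into $C$ families of independent variables. By H\"older's inequality, $\E\exp(c\sum_{v\in\mathcal F}Y_v^2)\le e^{C|\mathcal F|}$ for any set $\mathcal F$ of such nodes. Sum over trees again. The finitely many nodes of level $0$ are absorbed in $\Xi$.

(iii) Since $Q^2/2>d$, we can fix $\eps,\eps'>0$ such that a given node fails to be steep with probability at most $2^{-(d+\eps')N}$.

Fix a residue $a$ modulo $N$. For $k\equiv a$, we choose inductively a maximal $20\cdot2^{-k}$-separated set $V_k$ of level-$k$ nodes of $\SS$. For each $u\in V_k$ of the form $\pi^Nv$ with $v\in\SS$, we pick one such $v$, call it the \emph{successor} of $u$, and include it in $V_{k+N}$. This is allowed because successors of distinct nodes of $V_k$ are at least $12\cdot2^{-k}$ apart. Let $V$ be the union of the $V_k$. A node of $V$ without a successor has a leaf fewer than $N$ levels below it, and this leaf determines it. So $V$ contains at least $|V|-m$ successors.

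Each node of $V_{k+N}$ is within $24\cdot2^{-k}$ of a node of $V_k$. By \eqref{eq:count}, there are at most $e^{\varrho(R)}(C2^{dN})^{t}$ possible pairs $(V,V')$ with $|V|=t$ and $V'$ a subset of the successors. For a fixed pair, the steepness of the nodes of $V'$ is decided by disjoint parts of the noise. Let $c'=\eps'/(2d+2\eps')$. The expected number of pairs in which $|V'|\ge(1-c')t$ and no node of $V'$ is steep is therefore at most $e^{\varrho(R)}(C2^{-\eps'N/2})^t$. This is summable over $t\ge1$, $N\ge N_0$ and $a$.

Hence almost surely every such $V$ contains at least $c'|V|-m-\Xi$ steep successors. By maximality, the sizes $|V|$ add up over the $N$ residues to at least $c|\SS|$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:cover}}
Take $\delta_0=\min(c_1/2,1/(4\Delta))$ in Lemma~\ref{lm:peierls}, and write $\TT=\TT(P)$. For $w\in P$, let $v_i(w)$ be a level-$i$ node nearest to $w$. These nodes are met and each is a parent of the next. So they belong to $\TT$ up to and including the first stopped one, which proves \ref{C1}.

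Put $O_v=\sum_{i\ge0}2^{-i}Y_{\pi^iv}$, the sum running over the ancestors of $v$. Then $\chi_v$ oscillates by at most $16O_v$ on $\B_8$, and $\|\chi_v-\chi_v(0)\|\le CO_v$. Let $p=2d+1$ and
\[
e(b)=\#\{v\in\TT:O_v>b\}.
\]
At most $Ck_s$ nodes have an endpoint of $P$ in $B_v^*$. We write $\err$ for any quantity which, for large $s$, is $O(s^{d+1/2})$ uniformly in $P$.

\textbf{Step 1: few nodes are tall.} For $b\ge4$ let $j=\lceil p\log_2b\rceil$. Call $u\in\TT$ \emph{tall} if its level $k$ is at most $k_s-j$ and $\chi_u>j(b+Q)$ on $\B_8$. We claim that
\begin{equation}\label{eq:tall}
\#\{\text{tall nodes}\}\le C\bigl(j\,e(b)+k_s+b^{-p}n\bigr).
\end{equation}
Discard $u$ if $B_u^*$ contains an endpoint of $P$, or contains the centre of a node $v\in\TT$ with $O_v>b$ and level in $[k,k+j]$. This discards at most $C(je(b)+k_s)$ nodes.

For a remaining $u$, the path has a piece of diameter at least $r_u/2$ in $\bar B(z_u,3r_u/2)$. Let $w$ lie on this piece. The node $v_{k+1}(w)$ is a child of the unstopped node $u$, so it is in $\TT$. If $v_i(w)\in\TT$ and $k<i\le k+j$, then $X_i(w)\ge X_{i-1}(w)-b-Q$. By induction, $X_i(w)+s$ stays positive and $v_i(w)\in\TT$ for all $k<i\le k+j$. So $B_u^*$ contains at least $c2^j$ centres of nodes of $\TT$ of level $k+j$. Each is counted for at most $C$ nodes $u$, and \eqref{eq:tall} follows.

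\textbf{Step 2: subtrees with few leaves are small.} There is a constant $b_0$ such that, for $b\ge b_0$ and every $\SS\subset\TT$ which is closed under $\pi$ and has at most $m$ leaves,
\begin{equation}\label{eq:star}
|\SS|\le C\bigl(b^{3/2}(m+\Xi)+e(b)\log b+k_s+b^{-p}n\bigr).
\end{equation}
To see this, apply Lemma~\ref{lm:peierls}(iii) with $N=\lceil b^{3/2}\rceil$. Among the resulting steep nodes $v$, discard the leaves, the bad nodes, those with an endpoint of $P$ in $B_v^*$, and those for which $O_v$ or $O_{\pi^Nv}$ exceeds $b$. This discards at most $m+\delta_0|\SS|+\Xi+Ck_s+2e(b)$ nodes.

A remaining $v$ is unstopped, since it is not a leaf, so $\sup_{\B_8}\chi_v>0$. By steepness, $u=\pi^Nv$ satisfies $\chi_u\ge\eps N-32b$ on $\B_8$. For large $b$, this makes $u$ tall. The nodes $u$ are distinct, so \eqref{eq:tall} gives \eqref{eq:star}.

\textbf{Step 3: large gradients are rare.} Let
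\[
K=\max_{b\ge1}\,b^p\,\#\{v\in\TT:Y_v\ge b\}.
\]
If $O_v>b$, then $Y_{\pi^iv}\ge b2^{i/2}/4$ for some $i$. A node has at most $C2^{di}$ descendants $i$ levels below it. Since $p>2d$, it follows that $e(b)\le CKb^{-p}$ for $b\ge4$.

We claim that $K\le Cn+\err$. Assume $K>0$, let $b$ attain the maximum, and let $m=Kb^{-p}\ge1$. If $b$ is less than a large constant, then $K\le Cn$. Otherwise let $\SS$ consist of the $m$ nodes with $Y_v\ge b$ and their ancestors. Lemma~\ref{lm:peierls}(ii), \eqref{eq:star} and the bound $e(b)\le Cm$ give
\[
mb^2\le C\bigl(b^{3/2}(m+\Xi)+m\log b+k_s+b^{-p}n\bigr).
\]
The terms containing $m$ can be absorbed on the left, and $b^{3/2}\le(mb^2)^{3/4}$. So either $mb^2\le Cb^{-p}n$ or $mb^2\le C(\Xi^4+k_s)$. In the first case $K\le Cn$. In the second, $K\le(mb^2)^{p/2}\le\err$. This proves the claim, and hence
\begin{equation}\label{eq:rough}
e(b)\le Cb^{-p}n+\err\qquad(b\ge4).
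\end{equation}

\textbf{Step 4: conclusion.} Item \ref{C3} follows from \eqref{eq:rough}.

At least $n/\Delta-\err$ nodes of $\TT$ are unstopped, and at most $n/(4\Delta)+\Xi$ are bad. By \eqref{eq:tall} and \eqref{eq:rough}, there is a constant $b$ for which at most $n/(4\Delta)+\err$ nodes are tall or have $O_v>b$. Discard all these, and the nodes near the endpoints. Each of the remaining $n/(2\Delta)-\err$ unstopped nodes has $\sup\chi_v>0$, so its level is below $k_s/2$. As it is not tall, $\|\chi_v\|$ is bounded by a constant. This gives \ref{C2}.

For \ref{C4}, call a set of nodes \emph{separated} if the balls $B(z_v,10r_v)$ are disjoint. For such a set, all the functions $\chi_v|_{\B_8}$ depend only on the noise outside the disjoint regions $B(z_v,9r_v)\times(0,r_v)$. Conditioning on that noise shows that $m$ separated nodes all fail with probability at most $p(\delta)^m$. Given $\delta'>0$, take $p(\delta)$ small. By \eqref{eq:count}, outside an event of probability $e^{\varrho(R)-s}$, no tree of any size $n$ contains more than $\delta'n+s$ separated failing nodes.

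Choose a separated set of failing nodes of $\TT$ greedily, smallest first, and let $\SS$ consist of these nodes and their ancestors. Every failing node $v\in\TT$ is within $Cr_v$ of a node of $\SS$ of the same level. So there are at most $C|\SS|$ failing nodes. By \eqref{eq:star} and \eqref{eq:rough}, this is at most $C(b^{3/2}\delta'+b^{-p}\log b)n+\err$. Choose first $b$ and then $\delta'$. \qed

\section{Comparison up to constants}\label{sec:const}
\subsection{Consequences of the covering theorem}
Let $D$ be a weak exponential metric. For $k\in\Z$, define
\[
D^{[k]}_g(x,y)=D_{g(2^k\cdot)+Qk\log2}(2^{-k}x,2^{-k}y).
\]
These are weak exponential metrics, and they obey (V) with the same tightness bounds as $D$. In the coordinates of a node $v$ of level $k$, the metric $D_{h+s}$ becomes $D^{[k]}_{\phi_v+\chi_v}$.

Given $q\in(0,1)$ and a large $M$, we let the event of a shell $\Sh$ of $v$, with middle sphere $\Sp$, be the intersection of the following events.
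\begin{enumerate}[label={(S\arabic*)},itemsep=0pt]
\item\label{S1} $D^{[k]}_{\phi_v}(\Sp,\partial\Sh)\ge1/M$.
\item\label{S2} $\Sp$ has diameter at most $M$ for both $D^{[k]}_{\phi_v}(\cdot,\cdot;\Sh)$ and $\sK_{\phi_v}(\cdot,\cdot;\Sh)$.
\item\label{S3} $\sup_{w\in\Sp}\BE_w[\exp(-MF_{\phi_v}(\tau_\Sh))]\le q$.
\end{enumerate}
The probability of this intersection tends to one as $M\to\infty$, uniformly in $v$. For $D$ this follows from (III) and (V), because nearby points of $\Sp$ are joined by geodesics inside $\Sh$. For $\sK$ it follows from the positivity of $\rho$. For \ref{S3}, the expectation is continuous in $w$ by \eqref{eq:kato} and decreases to zero as $M\to\infty$, so Dini's theorem applies. We fix $q$ below in terms of $d$ and $\gamma$, and then fix $M$ so that Proposition~\ref{pr:cover} applies.

For a stopped node $v$, let $\hat B_v$ be the closed ball bounded by the middle sphere of one of its shells whose event occurs. If $v$ is terminal, let $\hat B_v=\bar B(z_v,2r_v)$ instead. By \ref{S2} and the choice of $k_s$, the sphere $\partial\hat B_v$ has diameter at most $M$ for $D_{h+s}$ and for $\sK_{h+s}(\cdot,\cdot;B_v^*)$. For terminal $v$, the same holds for the whole ball. Only terminal balls can contain the endpoints of $P$. The radii of the stopped nodes tend to zero uniformly as $s\to\infty$, because each $X_k$ is locally bounded.

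If two balls intersect and neither contains the other, then their boundaries intersect. Hence:
\begin{equation}\label{eq:spheres}
\text{if a finite union of closed balls is connected, so is the union of the boundaries of its maximal balls.}
\end{equation}

Now let $P$ join $x$ to $y$ in $\B_R$, and let $n=|\TT(P)|$. By \ref{C1} and \eqref{eq:spheres},
\begin{equation}\label{eq:cheap}
D_{h+s}(x,y)\le Mn,\qquad\sK_{h+s}(x,y;V)\le Mn,
\end{equation}
where $V$ is any open set containing $B_v^*$ for all stopped $v\in\TT(P)$.

In the other direction, $P$ crosses all shells of a typical node. By \ref{C2} and Lemma~\ref{lm:disjoint}, it crosses at least $c(c_0n-s^{d+1})$ disjoint shells on which \ref{S1}--\ref{S3} hold and $\chi_v\ge-M_0$. Therefore
\begin{equation}\label{eq:expensive}
n\le C\bigl(\len(P;D_{h+s})+s^{d+1}\bigr).
\end{equation}

\begin{proposition}\label{pr:const}
There are constants $c,C,s_0$ such that almost surely, for each $R$ and all large $s$, the following hold for all $x,y\in\B_R$.
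\begin{enumerate}[(a),itemsep=0pt]
\item $\sA_{h+s}(x,y)\le C(e^{\xi s}D_h(x,y)+s^{d+1})$.
\item For each stopping time $\sigma\le\tau_{\B_R}$ and each $n_0$,
\[
\BE_x\bigl[e^{-F_{h+s+s_0}(\sigma)};\,|\TT(B[0,\sigma])|\ge n_0\bigr]\le\exp(-n_0+Cs^{d+1}).
\]
\item For each open set $U\subset\B_R$ containing $x$, we have $\sa_{h+s}(x,U^c)\ge ce^{\xi s}D_h(x,U^c)-Cs^{d+1}$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (a), apply \eqref{eq:cheap}, \eqref{eq:expensive} and \ref{A1} to a geodesic, with $R$ enlarged so that it contains the geodesic.

For (b), choose $s_0$ with $e^{\alpha(s_0-M_0)}=M$. Fix $j$ shells with disjoint closures on which \ref{S3} holds and $\chi_v\ge-M_0$. Apply the strong Markov property each time $B$ hits the middle sphere of one of these shells for the first time. This shows that the paths which cross all $j$ shells before $\sigma$ contribute at most $q^j$. Now sum over trees of size $n\ge n_0$ and over the at most $4^n$ choices of shells. The result is at most
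\[
e^{\varrho(R)}\sum_{n\ge n_0}(4e\Delta)^nq^{c(c_0n-s^{d+1})}.
\]
The constants $c,c_0,\Delta$ do not depend on $q$ or $M$, so a small enough $q$ gives (b).

Item (c) follows from (b) with $\sigma=\tau_U$ and from the first bound in \eqref{eq:cheap}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:B}}
Proposition~\ref{pr:const} holds for all large real $s$, so it also holds for $\bh$. Write $D=D_\bh(x,y)$ and $\Phi=\Phi_t(x,y)$, and note that $F_{\bh+s}=e^{\alpha s}F_\bh$.

For the upper bound on $p_t$, we may assume $\Phi\ge1$ by Lemma~\ref{lm:kernel}. Let $U$ and $V$ be the $D_\bh$-balls of radius $D/2$ around $x$ and $y$. By Markov's inequality and Proposition~\ref{pr:const}(c),
\[
\BP_x[T_{U^c}\le t]\le\exp\bigl(e^{\alpha s}t-ce^{\xi s}D+Cs^{d+1}\bigr).
\]
Choose $s$ with $e^{\alpha s}t=\frac c2e^{\xi s}D$. Both sides are then comparable to $\Phi$, and $s$ is comparable to $|\log t|$. The same bound holds for $y$ and $V$, and \eqref{eq:hitup} with $t_1=t_2$ concludes.

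For the lower bound, let $C'$ be a large constant and choose $s$ with
\[
e^{\alpha s}=\max\bigl\{(C'D/t)^{\alpha/(\alpha-\xi)},\,t^{-1}|\log t|^{d+3/2}\bigr\}.
\]
Let $K=\bar B(y,t^{a_1})$ and $a=\sa_{\bh+s}(x,K)$. By Proposition~\ref{pr:const}(a) and \ref{A2}, we have $a\le C(e^{\xi s}D+|\log t|^{d+1})$. Hence $a+1\le e^{\alpha s}t/2$ for small $t$. By the definition of $a$,
\[
\BP_x[T_K\le t/2]\ge e^{-a}-e^{-a-1}.
\]
Since $e^{\alpha s}t\le C(\Phi+|\log t|^{d+3/2})$, the claim follows from \eqref{eq:hitlow}. \qed

\subsection{A reference metric that scales exactly}
\begin{lemma}\label{lm:reference}
Any two weak exponential metrics are bi-Lipschitz equivalent, with a deterministic constant. There is a weak exponential metric $D^*$ such that $(D^*)^{[k]}=D^*$ for all $k\in\Z$.
\end{lemma}
\begin{proof}
Impose \ref{S1} and \ref{S2} for both metrics. Apply \eqref{eq:expensive} to a geodesic of one and \eqref{eq:cheap} to the other, and let $s\to\infty$. The constant depends only on $M$, and (III) extends the bound from $h$ to all fields.

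In particular, all the metrics $D^{[k]}$ are within a single constant factor of $D$. Let $D^*$ be the length metric induced by $\sup_kD^{[k]}$. Suppose that a path is parametrised by $D$-length and has $D^{[k]}$-speed $\nu_k(t)$. Then its $D^*$-length is $\int\sup_k\nu_k(t)\,dt$. This formula gives (II) and (III), while (I), (IV) and (V) are immediate. Rescaling by $2$ permutes the metrics $D^{[k]}$, and so preserves $D^*$.
\end{proof}

\section{Convergence of the Agmon distance}\label{sec:conv}
From now on $D$ is a weak exponential metric with $D^{[k]}=D$ for all $k$. We say that $C'\ge0$ is \emph{admissible} along a sequence of values $s\to\infty$ if, for every $R$,
\[
\sup_{x,y\in\B_R}\bigl(e^{-\xi s}\sA_{h+s}(x,y)-C'D_h(x,y)\bigr)_+\longrightarrow0\quad\text{in probability}.
\]
Let $C_*$ be the smallest constant that is admissible along every sequence. By Proposition~\ref{pr:const}(a) and (c), it exists and is positive.

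\begin{proposition}\label{pr:conv}
As $s\to\infty$, $e^{-\xi s}\sA_{h+s}\to C_*D_h$ in probability, locally uniformly.
\end{proposition}

\subsection{One sequence controls all sequences}
\begin{lemma}\label{lm:onesequence}
If $C'$ is admissible along some sequence, then $C'\ge C_*$.
\end{lemma}
\begin{proof}
Fix $\delta>0$.

\textbf{Step 1: localisation.} Say that a field $g$ is \emph{$\ell$-sharp} if $\rho_{g+\ell}\le1$ on $\bar\B_2$ and, for all $w,w'\in\bar\B_2$,
\[
e^{-\xi\ell}\sA_{g+\ell}(w,w';\B_7)\le C'D_g(w,w';\B_3)+\delta\min\{1,D_g(\partial\B_1,\partial\B_2)\}.
\]
This is an event for $g|_{\B_7}$. We claim that $h$ is $\ell$-sharp with probability tending to one along the given sequence.

Indeed, cut a nearly optimal path from $w$ to $w'$ in $\B_3$ into $N$ pieces of equal length. Take $N$ so large that, with high probability, each piece is much shorter than $D_h(\partial\B_4,\partial\B_7)$. By admissibility and Proposition~\ref{pr:const}(c), forbidding Brownian motion to leave $\B_7$ increases the Agmon distance between the ends of a piece by at most $\log2$. The triangle inequality now proves the claim.

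Fix $M_1\ge M(\delta)$ with $e^{-\xi M_1}\le\delta$. By \eqref{eq:ac}, we can fix $\ell\ge M_1$ in the sequence such that $\phi+\chi$ is $\ell$-sharp with probability at least $1-p(\delta)$ whenever $\|\chi\|\le3M_1$. Let $E_v$ be the event that $\|\chi_v\|>3M_1$ or that $\phi_v+\chi_v$ is $\ell$-sharp.

\textbf{Step 2: a crude bound.} Apply \eqref{eq:cheap} and \eqref{eq:expensive} to paths in a compact part of a shell $\Sh$. Since $\phi-h$ is locally bounded, we find that almost surely
\[
\sup_{\ell'\ge0}\,\sup_{w,w'\in\Sp}e^{-\xi\ell'}\sK_{\phi+\ell'}(w,w';\Sh)<\infty.
\]
We add to the shell events the requirement that this quantity, for $\phi_v$, is at most $M$, and we enlarge $M$ accordingly. The new $M$ does not depend on $\delta$.

\textbf{Step 3: following a geodesic.} Let $P$ be a $D_h$-geodesic from $x$ to $y$, and form its tree, of size $n$, for the field $h+s$. Call a stopped node \emph{exceptional} if it is of one of three types:
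\begin{enumerate}[(1),itemsep=0pt]
\item it is terminal;
\item $\chi_v\le-M_1$ on $\B_8$;
\item $\|\chi_v-\chi_v(0)\|>M_1$, or $E_v$ fails.
\end{enumerate}
For every other stopped node, $\|\chi_v\|\le3M_1$ and $\phi_v+\chi_v$ is $\ell$-sharp.

For types (1) and (2), the $\sK_{h+s+\ell}$-diameter of $\partial\hat B_v$ is at most $M\delta e^{\xi\ell}$. For type (3) it is at most $Me^{\xi\ell}$, and by \ref{C3} and \ref{C4} there are at most $2\delta n+2s^{d+1}$ such nodes. Let $\mathcal W$ be the union of the balls $\hat B_v$ of the exceptional nodes.

We now move along $P$, starting from $x\in\mathcal W$. On reaching a component of $\mathcal W$, jump to the last point of $P$ in that component. By \eqref{eq:spheres} and \ref{A1}, all jumps together cost at most $Ce^{\xi\ell}(\delta n+s^{d+1})$ for $\sA_{h+s+\ell}$.

At a point outside the interior of $\mathcal W$, \ref{C1} provides a non-exceptional stopped node $v$ with the point in $B(z_v,r_v)$. Follow $P$ until it leaves $B(z_v,2r_v)$ or reaches a new component of $\mathcal W$. Let $L$ be the $D_{h+s}$-length of this piece. In the first case it costs at most $e^{\xi\ell}(C'+\delta)L$. In the second case, which occurs at most $n$ times, it costs at most $e^{\xi\ell}(C'L+\delta)$.

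Summing, and bounding $n$ by \eqref{eq:expensive}, we get
\[
e^{-\xi\ell}\sA_{h+s+\ell}(x,y)\le(C'+C\delta)D_{h+s}(x,y)+Cs^{d+1}.
\]
With probability tending to one as $s\to\infty$, this holds for all $x,y$ in a given ball. Hence $C_*\le C'+C\delta$, and $\delta$ is arbitrary.
\end{proof}

\subsection{Shortcuts}
For the rest of this section we assume, aiming for a contradiction, that for some $x_0\neq y_0$ and $c'<C_*$,
\begin{equation}\label{eq:hyp}
\limsup_{s\to\infty}\P\bigl[\sA_{h+s}(x_0,y_0)\le c'e^{\xi s}D_h(x_0,y_0)\bigr]>0.
\end{equation}
We first show that the cheap route can be kept away from two arcs which give access to its ends.

\begin{lemma}\label{lm:shortcut}
There are $c''<C_*$, positive numbers $\tau,p',R_0$, a sequence $s_n\to\infty$, and the following deterministic sets:
\begin{itemize}[itemsep=0pt]
\item closed balls $K_1,K_2$ centred at $x_0,y_0$, whose doubles $K_1^+,K_2^+$ are disjoint subsets of $\B_{R_0}$;
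\item disjoint polygonal arcs $\Gamma_1,\Gamma_2\subset\bar\B_{R_0+1}$, where $\Gamma_i$ joins the interior of $K_i$ to $\partial\B_{R_0+1}$ and avoids $K_{3-i}^+$;
\item an open set $V\subset\B_{R_0}$ whose closure avoids $\Gamma_1\cup\Gamma_2$.
\end{itemize}
For each $n$, with probability at least $p'$,
\begin{equation}\label{eq:shortcut}
\sa_{\phi+s_n}(x_0,K_2;V)\le c''\tau e^{\xi s_n}\qquad\text{and}\qquad D_\phi(K_1^+,K_2^+;\B_{R_0+1})\ge\tau.
\end{equation}
\end{lemma}
\begin{proof}
We restrict to a sequence along which the event in \eqref{eq:hyp} has probability bounded below. Each choice below discards an event of arbitrarily small probability.

Fix $\delta>0$ with $c''=c'(1+\delta)^3<C_*$. Choose the balls so small that $D_h(x_0,y_0)\le(1+\delta)D_h(K_1^+,K_2^+)$. For large $s$ we have $\sa_{h+s}(x_0,K_2)\le\sA_{h+s}(x_0,y_0)$.

By Proposition~\ref{pr:const}(b) and (c), we can choose $R_0$ and $\Lambda$ such that at least half of $e^{-\sa_{h+s}(x_0,K_2)}$ comes from Brownian paths which stay in $\B_{R_0}$ and whose tree for $h+s-s_0$ has at most $\Lambda e^{\xi s}$ nodes. Consider such a path. By \eqref{eq:spheres}, we can tour the boundaries of the maximal balls $\hat B_v$ along a spanning tree of their intersection graph. This gives a curve of $D_h$-length at most $C\Lambda$, starting near $x_0$, whose $o(1)$-neighbourhood contains the Brownian path.

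A curve of finite $D_h$-length has topological dimension at most one. Since $d>2$, a compact set of dimension at most one does not disconnect any connected open subset of $\R^d$ \cite[Chapters~IV and~VII]{HW}. So each such curve is disjoint from some pair $(\Gamma_1,\Gamma_2)$ as in the statement, taken from a fixed countable family. The curves of length at most $C\Lambda$ starting in $\bar B(x_0,1)$ form a compact set. Hence there are a deterministic finite list of pairs and an $\eps>0$ such that, with high probability, each of these curves is at distance more than $2\eps$ from some pair in the list.

For each pair, let $V$ be $\B_{R_0}$ minus the closed $\eps$-neighbourhood of the pair. For one of these finitely many sets, $\sa_{h+s}(x_0,K_2;V)\le\sa_{h+s}(x_0,K_2)+O(1)$. By the pigeonhole principle, we can fix $V$, and a number $\tau$ with $D_h(K_1^+,K_2^+)\in[\tau,(1+\delta)\tau]$, and keep the probability bounded below along a subsequence. This gives \eqref{eq:shortcut} for $h$. That event depends only on the field in $\B_{R_0+1}$, where $h$ and $\phi$ have equivalent laws.
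\end{proof}

\subsection{Steering geodesics through a shortcut}
Fix distinct $x,y\in\B_R$. We use two scales. Trees, and the functions $\chi_v$, are formed for the field $g=h+\sigma$, where $\sigma$ is a large number. Agmon distances are computed for a much larger field. With $\ell_0$ a constant chosen below, we write
\[
\tilde\sA_g=e^{-\xi(s_n-\ell_0)}\sA_{g+s_n-\ell_0},\qquad\tilde\sa_g=e^{-\xi(s_n-\ell_0)}\sa_{g+s_n-\ell_0}.
\]
Given $\eta>0$, we call $g$ \emph{regular} if
\[
\tilde\sA_g\le C_*D_g+\eta\quad\text{on }\B_{R+8}\times\B_{R+8},\qquad\rho_{g+s_n-\ell_0}\le\eta2^{-k_\sigma}\quad\text{on }\B_{R+8}.
\]
For fixed $\sigma$, the probability of this event tends to one as $n\to\infty$.

Given $c_2,\eps_0>0$, we say that a node $v$ is \emph{marked} for $g$ if the following two conditions hold.
\begin{enumerate}[label={(M\arabic*)},itemsep=0pt]
\item\label{M1} Every $D_g$-geodesic from $x$ to $y$ has a segment in $B(z_v,4r_v)$ whose endpoints satisfy $\tilde\sA_g(w,w')\le C_*D_g(w,w')-c_2$.
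\item\label{M2} Points of $\bar B(z_v,5r_v)$ within distance $\eps_0r_v$ of each other are at $D_g$-distance less than $c_2/C_*$.
\end{enumerate}

\begin{lemma}\label{lm:force}
There are constants $\ell_0,c_2,\eps_0,\Lambda$ and $\eta\le\min(c_2/2,1/4)$, and a finite family $\mathfrak F$ of local shifts supported in $\B_3$, none depending on $\sigma,n,R,x,y$, with the following property. For each large $n$ there are ball events $E_v$ with failure probability $p(c_0/2)$. If $v$ is a typical node of the tree of a $D_g$-geodesic from $x$ to $y$ in $\B_R$, and $E_v$ occurs, then there is an $f\in\mathfrak F$ for which $g'=g+f$ satisfies the following. Here $f$ and $\omega_f$ are read in the coordinates of $v$.
\begin{enumerate}[(a),itemsep=0pt]
\item We have $|W(\omega_f)|\le\Lambda$, the ball $\bar B(z_v,5r_v)$ has $D_g$-diameter at most $\Lambda$, and $D_g(x,y)-\Lambda\le D_{g'}(x,y)\le D_g(x,y)$.
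\item If $g'$ is regular, then $v$ is marked for $g'$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work in the coordinates of $v$, where $g=\phi_v+\chi_v$. If $\|\chi_v\|>M_0$, we declare that $E_v$ occurs. Otherwise $E_v$ is the intersection of the finitely many requirements listed below, in which upper bounds on distances refer to internal metrics in $\B_7$. Since $|\chi_v|\le M_0$, each requirement can be given probability as close to one as we wish, uniformly in $\chi_v$, by a deterministic choice of the constant it introduces.

\textbf{Step 1: basic bounds.} Choose $m,\Lambda_1,\eps_1>0$ such that:
\begin{itemize}[itemsep=0pt]
\item $D_g(\partial\B_1,\partial\B_2)\ge m$ and $D_g(\partial\B_{7/2},\partial\B_4)\ge m$;
\item $\bar\B_5$ has diameter at most $\Lambda_1$, and so does $\partial\B_4$ for the internal metric of $\B_5\setminus\bar\B_3$;
\item points of $\bar\B_5$ within distance $\eps_1$ are at $D_g$-distance at most $m/10$.
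\end{itemize}

\textbf{Step 2: finding a shortcut.} Take many nodes $u$ of one much finer level, so far apart that their copies of $\B_{R_0+2}$ are disjoint and lie in $\B_1$. The restrictions of the fields $\phi_u$ to $\B_{R_0+1}$ are independent. We require that one of them satisfy \eqref{eq:shortcut}. We use the names $x_0,K_i,K_i^+,\Gamma_i,V$ for the images of these sets in that copy, and we write $U$ for the copy of $\B_{R_0+1}$. We require that all the functions $\chi_u$ lie in a fixed compact set of continuous functions on the closed copies.

Choose $\ell_0$ so negative that $e^{\xi\ell_0}D_{\phi_u}(x_0,K_2;V)\le m/8$ for all $u$. This internal distance is finite, because \eqref{eq:shortcut} forces $V$ to contain a path from $x_0$ to $K_2$. Choose $\delta>0$ such that
\[
c_2=\tfrac12\tau e^{\xi\ell_0}(C_*e^{-\xi\delta}-c'')>0.
\]
Then choose $\eta\le1/4$ with $(6C_*+3)\eta\le c_2$, $48\eta\le m$ and $4\eta\le\dist(x_0,K_2)$.

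\textbf{Step 3: the channel.} Let $w_1$ and $w_2$ be the first and last points of the geodesic on $\partial\B_3$. The geodesic meets $\B_1$, so $D_g(w_1,w_2)\ge2m$, and hence $|w_1-w_2|>\eps_1$. Let $w_i'$ be a point nearest to $w_i$ in a fixed $\eps_1/20$-net of $\partial\B_3$, and put $\mathcal M_i=\bar B(w_i',\eps_1/4)$. These two sets have $D_g$-diameter at most $m/10$.

Extend the $\Gamma_i$, outside $\bar U$, to disjoint polygonal arcs in $\B_3$ which end in $B(w_i',\eps_1/8)$ and avoid $\mathcal M_{3-i}$. Let $H_i$ be the union of the interior of $K_i$, the set $B(w_i',\eps_1/8)\cap\B_3$, and a thin tube around the extended arc. Then $H_i$ is open and connected, and $w_i\in\bar H_i$. Only finitely many configurations arise, and the requirements below are imposed for all of them.

Write $S^\eps$ for the closed $\eps$-neighbourhood of a set $S$. If the tubes are thin enough, there is a small $\eps_2>0$ such that
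\begin{equation}\label{eq:geometry}
H_1^{3\eps_2}\cap H_2^{3\eps_2}=\emptyset,\qquad V^{3\eps_2}\subset U,\qquad H_i^{\eps_2}\cap V^{2\eps_2}\subset K_i^+,\qquad H_i^{\eps_2}\setminus\B_{3-2\eps_2}\subset\mathcal M_i.
\end{equation}

\textbf{Step 4: the shift.} Choose $\Lambda_2>0$ such that $\Lambda_2\ge\ell_0-\chi_u$ on $U$, and such that every path in $\bar\B_3$ of Euclidean diameter at least $\eps_2$ has $D_{g+\Lambda_2}$-length greater than $\Lambda_1$. Next choose $\eps_3<\eps_2$ such that points of $\bar\B_5$ within distance $2\eps_3$ are at $D_{g+\Lambda_2+1}$-distance at most $\eta$. Let $H_i'\subset H_i$ be compact, connected and $\eps_3$-dense. Put $N=(H_1\cup V\cup H_2)^{\eps_3}$, and call $\B_{3-\eps_3}\setminus N$ the \emph{wall}.

We take $f$ compactly supported in $\B_3$ such that:
\begin{enumerate}[label={(F\arabic*)},itemsep=0pt]
\item\label{F1} $f\le\Lambda_2+1$ everywhere, $f\ge0$ outside $N$, and $f\ge\Lambda_2$ on the wall;
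\item\label{F2} $\chi_u+f\le\ell_0$ on $V$, and $\chi_u+f\ge\ell_0-\delta$ on $U\setminus(H_1\cup H_2)$;
\item\label{F3} $f$ is so negative on a neighbourhood of $H_i'$ that $H_i'$ has $D_{g'}$-diameter at most $\eta$.
\end{enumerate}
These conditions are compatible. They leave room for a small mollification and for a small error in $\chi_u$. So $f$ can be taken from a fixed finite family $\mathfrak F$ of local shifts. Finally, choose $\Lambda\ge\Lambda_1$ with $|W(\omega_f)|\le\Lambda$ for all $f\in\mathfrak F$, and choose $\eps_0$ such that \ref{M2} holds for $g+\Lambda_2+1$. This completes the definition of $E_v$, and \ref{M2} holds for $g'$.

\textbf{Step 5: new geodesics pass through the channel.} By \ref{F1} and \ref{F3}, each $H_i^{\eps_3}$ has $D_{g'}$-diameter at most $3\eta$. By \ref{F2} and Step~2, any point of $H_1^{\eps_3}$ is then within $D_{g'}$-distance $m/4$ of any point of $H_2^{\eps_3}$. The old geodesic is unaffected before $w_1$ and after $w_2$, so
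\begin{equation}\label{eq:gain}
D_{g'}(x,y)\le D_g(x,y)-2m+m/4.
\end{equation}
Since $g=g'$ outside $\B_3$, we also have $D_g(x,y)\le D_{g'}(x,y)+\Lambda_1$. This proves (a).

Let $P'$ be a $D_{g'}$-geodesic from $x$ to $y$. Its length between visits to $\partial\B_4$ is at most $\Lambda_1$, so each of its subpaths in the wall has diameter less than $\eps_2$. By \eqref{eq:gain} and \ref{F1}, it visits $N$. Let $w$ and $w'$ be its first and last points in $N$. Neither lies in $\B_{3-2\eps_2}$, because $P'$ would have to cross the wall to get there. By \eqref{eq:geometry}, each of them lies in $H_i^{\eps_3}\cap\mathcal M_i$ for some $i$.

The length of $P'$ is at least $D_g(x,w)+D_g(w',y)$. Unless $w\in\mathcal M_1$ and $w'\in\mathcal M_2$, this sum is at least $D_g(x,y)-m/5$, which contradicts \eqref{eq:gain}. So the segment of $P'$ from $w$ to $w'$ joins $H_1^{\eps_3}$ to $H_2^{\eps_3}$. Its length is at most $m/4$, so it stays in $\B_4$.

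\textbf{Step 6: the segment is a shortcut.} Take a subpath $\Gamma$ of this segment which joins $H_1^{\eps_3}$ to $H_2^{\eps_3}$ and avoids both sets in between. Each point of $\Gamma$ is within $\eps_2$ of an interior point of $\Gamma$ that is not in the wall. Such a point lies in $V^{\eps_3}$ or outside $\B_{3-\eps_3}$. By connectedness, either $\Gamma\subset V^{2\eps_2}$ or $\Gamma$ avoids $\B_{3-2\eps_2}$.

In the second case, $\Gamma$ joins $\mathcal M_1$ to $\mathcal M_2$ through a region where $f\ge0$. Its length is then at least $2m-m/5$, which is impossible. So $\Gamma$ joins $K_1^+$ to $K_2^+$ inside $U$. By \ref{F2} and \eqref{eq:shortcut},
\[
D_{g'}(w,w')\ge\tau e^{\xi(\ell_0-\delta)}.
\]
On the other hand, \ref{F2}, \eqref{eq:shortcut} and monotonicity give $\tilde\sa_{g'}(x_0,K_2)\le c''\tau e^{\xi\ell_0}$. If $g'$ is regular and $n$ is large, then \ref{A3} yields
\[
\tilde\sA_{g'}(w,w')\le\tilde\sA_{g'}(w,x_0)+\tilde\sa_{g'}(x_0,K_2)+\sup_{w''\in K_2}\tilde\sA_{g'}(w'',w')+\eta\le c''\tau e^{\xi\ell_0}+(6C_*+3)\eta.
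\]
The last two displays give \ref{M1}.
\end{proof}

\subsection{Counting modifications}
Let $Y=\bar B(y,2^{-k_\sigma})$, and define the \emph{deficit}
\[
\mathcal D(g)=C_*D_g(x,y)-\tilde\sa_g(x,Y).
\]
The next lemma says that one modification increases the deficit by a bounded amount, and that a small deficit leaves few nodes at which a modification could have been made.

\begin{lemma}\label{lm:deficit}
Let $g$ be regular and let $n$ be large.
\begin{enumerate}[(a),itemsep=0pt]
\item In the setting of Lemma~\ref{lm:force}, $\mathcal D(g')\le\mathcal D(g)+C$.
\item At most $C(\mathcal D(g)+1)$ nodes centred in $\B_{R+1}$ are marked for $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $u(w)$ and $u'(w)$ be $\BE_w[e^{-F(\sigma_Y)};\sigma_Y<\infty]$ for the fields $g+s_n-\ell_0$ and $g'+s_n-\ell_0$. Let $S$ and $S'$ be the spheres of radii $4r_v$ and $5r_v$ around $z_v$. The two fields agree outside $B(z_v,3r_v)$, and $x$ and $Y$ lie outside $B(z_v,7r_v)$.

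From $S'$, Brownian motion ever hits $S$ with probability $(4/5)^{d-2}<1$. Paths that reach $Y$ without hitting $S$ contribute equally to $u$ and $u'$. Hence
\[
\max_Su'\le\max_{S'}u'\le\max_{S'}u+(4/5)^{d-2}\max_Su',
\]
so that $\max_Su'\le C\max_{S'}u$. By \eqref{eq:triangle}, \ref{A3}, regularity and Lemma~\ref{lm:force}(a),
\[
\max_{S'}u\le\exp\bigl(Ce^{\xi(s_n-\ell_0)}\bigr)\min_Su.
\]
Decomposing the path from $x$ at its first visit to $S$, we obtain $\tilde\sa_{g'}(x,Y)\ge\tilde\sa_g(x,Y)-C$. Since $D_{g'}(x,y)\le D_g(x,y)$, this proves (a).

(b) Fix a geodesic, and choose for each marked node a segment as in \ref{M1}. Each segment has length at least $c_2/C_*$. By \ref{M2}, if the segments of two nodes overlap, then the ratio of their radii is bounded. So each time belongs to at most $C$ segments, and the segments split into at most $C$ families of disjoint ones.

If such a family has $J$ members, the triangle inequality and regularity give
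\[
\tilde\sa_g(x,Y)\le\tilde\sA_g(x,y)\le C_*D_g(x,y)-Jc_2+(J+1)\eta.
\]
As $\eta\le c_2/2$, we get $J\le C(\mathcal D(g)+1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:conv}]
We continue to assume \eqref{eq:hyp}. Let $\kappa\in(0,1/2)$ be a constant to be chosen, and write $L=D_g(x,y)$ and $L_0=e^{\xi\sigma/2}$. For $t\ge0$, consider the event
\[
\mathcal E_t=\{\mathcal D(g)\le\kappa L+t,\ L\ge L_0-t\}.
\]
Fix $\delta>0$ and $t_*>0$. Choose $R$, and then $\sigma$, so large that $t_*+1\le\kappa L_0$ and that the following hold outside an event of probability $\delta$, uniformly in $n$: we have $L\ge L_0$, the geodesics from $x$ to $y$ stay in $\B_R$, and the conclusions of Proposition~\ref{pr:cover} hold for $g$ and the events $E_v$, with $c_0/2$ in \ref{C4}.

Call a non-terminal node $v$ a \emph{candidate} if Lemma~\ref{lm:force} applies to it. Outside the exceptional event there are at least $c_3L$ candidates, by \ref{C2}, \ref{C4} and \eqref{eq:cheap}.

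Let $v$ be a candidate with shift $f$, and suppose that $g$ is regular and in $\mathcal E_t$. By Lemmas~\ref{lm:force} and~\ref{lm:deficit}(a), the field $g'$ is in $\mathcal E_{t+t_1}$ for a constant $t_1$, and $v$ is marked for $g'$ unless $g'$ fails to be regular. Moreover $1/L$ does not decrease. Since $|W(\omega_f)|\le\Lambda$, the Cameron--Martin density of the shift is bounded by a constant. For fixed $\sigma$ there are finitely many pairs $(v,f)$, so failures of regularity contribute $o(1)$ as $n\to\infty$. Summing over $(v,f)$, we obtain for $t+t_1\le t_*$
\begin{align*}
c_3\bigl(\P[\mathcal E_t]-\delta\bigr)
&\le\E\bigl[L^{-1}\#\{\text{candidates}\};\ \mathcal E_t,\ g\text{ regular}\bigr]+o(1)\\
&\le C\,\E\bigl[L^{-1}\#\{\text{marked nodes}\};\ \mathcal E_{t+t_1},\ g\text{ regular}\bigr]+o(1)\\
&\le C_1\kappa\,\P[\mathcal E_{t+t_1}]+o(1).
\end{align*}
The last line uses Lemma~\ref{lm:deficit}(b), and the bound $t+t_1+1\le2\kappa L$ on $\mathcal E_{t+t_1}$.

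The constants $c_3,C_1,t_1$ do not depend on $x,y,R,\sigma,\delta$ or $\kappa$. Fix $\kappa\le\min(c_3/(2C_1),C_*)$ and take $t_*=jt_1$. Iterating $j$ times gives
\[
\limsup_{n\to\infty}\P[\mathcal E_0]\le2^{-j}+2\delta.
\]
So with probability as close to one as we wish, $\tilde\sa_g(x,Y)\le(C_*-\kappa)L$. The set $Y$ has $D_g$-diameter at most $1$, so \ref{A3} and regularity then give $\tilde\sA_g(x,y)\le(C_*-\kappa)L+C$. In terms of $s=\sigma+s_n-\ell_0$, this reads
\[
e^{-\xi s}\sA_{h+s}(x,y)\le(C_*-\kappa)D_h(x,y)+Ce^{-\xi\sigma}.
\]
The same $\sigma$ and $n$ can be used for any finite set of pairs $(x,y)$. A diagonal argument, the triangle inequality and the admissibility of $C_*$ now show that $C_*-\kappa$ is admissible along some sequence. This contradicts Lemma~\ref{lm:onesequence}.

Thus \eqref{eq:hyp} fails for all $x_0\neq y_0$ and $c'<C_*$. Together with the admissibility of $C_*$, this gives convergence in probability for each fixed pair of points. The triangle inequality and the locally uniform upper bound make the convergence locally uniform.
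\end{proof}

\section{Proof of Varadhan's formula}\label{sec:var}
\begin{proof}[Proof of Theorem~\ref{th:A}]
Take $D=D^*$ from Lemma~\ref{lm:reference}. Put $\theta=1/\dw<1/2$ and $v_t=t^{-\theta/(1-\theta)}=t^{-1/(\dw-1)}$. For $u>0$, define $s$ by $e^{\alpha s}=uv_t/t$, so that $e^{\xi s}=u^\theta v_t$.

Let $r_t$ be either $t^{a_1}$ or $1/|\log t|$, and let $T$ be the time at which the LBM hits $\bar B(y,r_t)$. Proposition~\ref{pr:conv}, \ref{A2} and \ref{A3} give
\begin{equation}\label{eq:laplace}
-v_t^{-1}\log\BE_x\bigl[e^{-uv_tT/t}\bigr]\longrightarrow u^\theta\beta(x,y),\qquad\beta=C_*D_h,
\end{equation}
in probability, uniformly in $x,y\in\B_R$. Here \ref{A3} applies unless $x$ is within $o(1)$ of $y$, and in that case the upper bound alone suffices.

The left side of \eqref{eq:laplace} is monotone in $u$, so the convergence is locally uniform in $u$. Adding a constant $a$ to the field multiplies $T$ by $e^{\alpha a}$ and $D$ by $e^{\theta\alpha a}$. Hence \eqref{eq:laplace} still holds after adding a random constant to $h$, and in particular it holds for $\bh$.

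Every sequence $t\to0$ has a subsequence along which \eqref{eq:laplace} holds almost surely, for all $u$, uniformly in $x,y$. Along it, let $(x_t,y_t)\to(x,y)$, write $\beta=\beta(x,y)$, and fix $b>0$. We claim that
\begin{equation}\label{eq:tauber}
-v_t^{-1}\log\BP_{x_t}[T\le bt]\longrightarrow\sup_{u>0}(\beta u^\theta-bu)=(1-\theta)\,\theta^{\frac\theta{1-\theta}}\,\beta^{\frac1{1-\theta}}\,b^{-\frac\theta{1-\theta}}.
\end{equation}
This is the usual exponential Tauberian argument. Markov's inequality bounds the probability from above. For the lower bound, tilt the law by $e^{-uv_tT/t}$. By \eqref{eq:laplace} for nearby values of $u$, the ratio $T/t$ then converges in probability to $\theta\beta u^{\theta-1}$. Choose $u$ so that this limit is slightly less than $b$, or let $u\to0$ if $\beta=0$.

Define
\[
\fd=(1-\theta)^{1-\theta}\,\theta^\theta\,C_*D.
\]
For $b=1$, the limit in \eqref{eq:tauber} is $\fd_\bh(x,y)^{\dw/(\dw-1)}$. The lower bound on $p_t(x_t,y_t)$ follows from \eqref{eq:hitlow} and \eqref{eq:tauber}, with $r_t=t^{a_1}$ and $b\uparrow1$.

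For the upper bound, we may assume $x\neq y$ by Lemma~\ref{lm:kernel}. Take $r_t=1/|\log t|$, and apply \eqref{eq:hitup} with $V=B(y_t,r_t)$, $U=\R^d\setminus\bar V$ and $t_2=t^2$. The first probability is controlled by \eqref{eq:tauber}. By H\"older continuity, $D_\bh(y_t,V^c)\ge|\log t|^{-C}$ for small $t$. So, as in the proof of Theorem~\ref{th:B}, the second probability is at most $\exp(-v_t^{3/2})$, which is negligible. The sequences $(x_t,y_t)$ were arbitrary, so the convergence is uniform on $\B_R\times\B_R$.

It remains to check (i) and (ii). Let $\Psi$ be a similarity. The field $\bh\circ\Psi+Q\log|\Psi'|$ is an LGF plus a random constant, and its heat kernel is $|\Psi'|^{d-2}p_t(\Psi\cdot,\Psi\cdot)$. Applying the formula just proved to both fields gives (i) for $\bh$, and (III) extends it to all fields.

The first part of (ii) is Lemma~\ref{lm:reference}. If a weak exponential metric satisfies (i) for $\Psi(x)=2x$, then Section~\ref{sec:conv} and the argument above apply to it directly. So a deterministic multiple of it is given by the same limit as $\fd$.
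\end{proof}

\end{document}
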